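\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\an}{\operatorname{an}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Computing the site percolation threshold of the square lattice in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complexity of approximating the critical probability of site percolation on $\Z^2$. We prove that a deterministic algorithm finds it to within $2^{-k}$ in time $\exp(O(k^{3/4}))$. The algorithm is a real-space renormalization whose error bounds are uniform in the density, and hence hold at criticality.
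\end{abstract}

\maketitle

\section{Introduction}

The critical probability $p_c$ of site percolation on the square lattice is a standard example of a critical point for which no formula is known. Numerical work gives $p_c\approx 0.592746$. Many further digits have been estimated by extrapolating exact results for small systems, \cite{Jac15,Mer22}, but these extrapolations rest on unproved finite-size expansions. Simulation can be turned into rigorous confidence intervals, \cite{BBW05}, which led to the interval $[0.5925,0.5930]$ in \cite{RW07}.

H\"aggstr\"om \cite{Hag08} proved that percolation thresholds of $\Z^d$ are computable numbers. This leaves the question of how fast such a number can be computed. Finite-size criteria resolve $p_c$ to within $2^{-k}$ on a lattice of side $L=2^{\Theta(k)}$. Sampling that lattice gives a randomized algorithm with running time $2^{\Theta(k)}$. Exact transfer matrices, \cite{Mer22}, take time exponential in $L$, and thus doubly exponential in $k$. To our knowledge, no algorithm with running time $2^{o(k)}$ was known, deterministic or randomized. Such an algorithm cannot even visit all sites of the lattice, so some form of renormalization is called for.

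Finite renormalization schemes for percolation were proposed by Langlands and Lafortune \cite{LL94}, without a proof of convergence. Schramm and Smirnov \cite{SS11} showed that, for a given accuracy, critical crossings can be glued from a bounded amount of data. Tensor network renormalization, \cite{EV15}, performs very well in practice. Its rigorous study was begun by Kennedy and Rychkov \cite{KR22} near the high-temperature fixed point, with the critical point as the stated goal.

In Theorem~\ref{thm:pc} we show that $p_c$ can be computed in subexponential time. We repeatedly replace the law of a block by a law supported on few configurations, in such a way that connections outside a neighbourhood of the block hardly notice. This is possible because the influence of the block, transmitted through a surrounding ring, is described by a matrix of small numerical rank. To prove this, we cut the ring into nested layers, split each layer into a low-rank part and a small remainder, and multiply the remainders. The device comes from the theory of $\mathcal H$-matrices, where it is due to Bebendorf and Hackbusch \cite{BH03}; see \cite{AFM21} for a formulation in terms of single- and multi-step operators. We use it twice: once to obtain the rank bound, and once to keep the errors of earlier steps from being amplified. The passage from a low-rank approximation to a sparse positive measure by Carath\'eodory's theorem is borrowed from kernel quadrature, \cite{HOL22}. The main probabilistic input is Aizenman's bound on the number of crossing clusters, \cite{Aiz97}.

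The paper is organized as follows. Section~\ref{sec:main} introduces the model and its coarse versions, and states the results. Section~\ref{sec:proof} contains the proofs. We describe how large clusters are recorded in Sections~\ref{ssec:nodes} and~\ref{ssec:tests}, define the renormalization step in Section~\ref{ssec:step}, and compare different levels in Section~\ref{ssec:compare}. The central low-rank estimate is in Section~\ref{ssec:rank}.

A word on notation: Distances are measured in the maximum norm. Constants written $c$, $C$ or hidden in $O(\cdot)$ are absolute. Running times refer to a deterministic Turing machine. For a matrix $M$, we write $\|M\|_1$ for the sum of the absolute values of all entries, and $\|M\|$ for the largest such sum along a row. The norm $\|\cdot\|$ is submultiplicative.

\section{Main results}\label{sec:main}

\subsection{The percolation problem}

Let $L\ge4$ be a power of two and $\T:=(\Z/L\Z)^2$. A configuration $\omega\in\{0,1\}^{\T}$ declares each site open or closed. An edge is open if both of its ends are. Under $\Pp^p$, the sites are open independently with probability $p$. As usual, $p_c$ is the infimum of those $p$ for which the same model on $\Z^2$ has an infinite open cluster.

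\begin{definition}
A configuration \emph{wraps} if it contains a non-contractible open cycle. We denote the $\Pp^p$-probability of this event by $\psi_L(p)$.
\end{definition}

A \emph{box} is a square of sites of side less than $L/2$, and a \emph{ring} is the difference of two concentric boxes. A \emph{crossing cluster} of a ring is a component of the open subgraph of the ring that meets both its inner and its outer boundary.

\begin{definition}
For $W\subseteq\T$, let $\partial W$ be the set of sites of $W$ with a neighbour outside $W$. The \emph{pattern} $\Pi_W$ is the set of open sites of $\partial W$, together with its partition by open paths in $W$.
\end{definition}

If $W$ contains disjoint sets $W_1,W_2$, then $\Pi_W$ is determined by $\Pi_{W_1}$, $\Pi_{W_2}$ and the states of the remaining sites of $W$. We refer to this as \emph{gluing}. Likewise, for a box $\Lambda$, the pattern $\Pi_\Lambda$ and the states of the sites outside $\Lambda$ determine whether $\omega$ wraps.

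\subsection{Two percolation estimates}

The following lemmas are versions of known results. We need them uniformly in $p$, and give the short proofs in Section~\ref{ssec:perc}.

\begin{lemma}\label{lem:arms}
For every $B\ge1$ there are $c_B,m_B>0$ with the following property. For all $p\in[0,1]$, $\ell\ge1$ and $m\ge m_B$, a ring of width $\ell$ and outer side at most $3B\ell$ has more than $m$ crossing clusters with $\Pp^p$-probability at most $\exp(-c_Bm^2)$.
\end{lemma}

\begin{lemma}\label{lem:window}
There are $c,\alpha>0$ such that, for all $\delta>0$, we have $\psi_L(p)\le L^2e^{-c\delta L^\alpha}$ if $p\le p_c-\delta$, and $1-\psi_L(p)\le L^2e^{-c\delta L^\alpha}$ if $p\ge p_c+\delta$.
\end{lemma}

\subsection{Coarse models}

We fix the constants
\[
R:=10,\qquad q:=32,\qquad r:=Rq^2,\qquad w:=100r,
\]
and let $B$ be the least power of two with $B\ge10w$. Set $\ell_j:=B^j$. Suppose that $L\ge B^2$, and let $J\ge1$ be such that $B\le L/\ell_J<B^2$.

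For $0\le j\le J$, the \emph{cells of level $j$} are the squares $\ell_jx+\{0,\dots,\ell_j-1\}^2$, which we identify with their indices $x\in(\Z/(L/\ell_j)\Z)^2$. Distances between cells of one level are distances between indices. For a cell $X$ of level $j+1$, we write $[X]$ for the set of its $B^2$ subcells of level $j$.

\begin{definition}
Number the residue classes of indices modulo $q$ by $1,\dots,q^2$ and call them \emph{colours}. A cell $y$ is a \emph{parent} of a cell $x$ of the same level if $|x-y|\le R$ and $y$ has smaller colour than $x$. A set of cells is \emph{ancestral} if it contains the parents of all its elements. The least ancestral set containing $S$ is denoted by $\an(S)$.
\end{definition}

The set $\an(S)$ lies within distance $r$ of $S$. Since $q>2R$, a cell and its parents have pairwise different colours.

\begin{definition}
The \emph{territory} of a cell $X$ of level $j+1$ is the set of level-$j$ cells
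\[
T(X):=\an([X])\setminus\bigcup_{Y\text{ parent of }X}\an([Y]).
\]
The \emph{region} of a cell is defined by $\hat x:=\{x\}$ at level $0$, and by $\hat X:=\bigcup_{y\in T(X)}\hat y$ at higher levels. The \emph{label} $\omega_x$ of a cell $x$ is the restriction of $\omega$ to $\hat x$. For a set $S$ of cells, $\omega_S:=(\omega_x)_{x\in S}$.
\end{definition}

\begin{lemma}\label{lem:terr}
The territories partition the cells of level $j$. If $\cD$ is an ancestral set of level $j+1$, then $T(\cD):=\bigcup_{X\in\cD}T(X)$ is ancestral. The regions of each level partition $\T$, and the configuration on a cell $x$ is determined by the labels within distance $1$ of $x$.
\end{lemma}

\begin{proof}
Fix $y$. As $B>2r$, the cells $X$ with $y\in\an([X])$ are pairwise adjacent. Hence $y$ lies in the territory of the one with the least colour, and in no other. It follows that $T(\cD)=\bigcup_{X\in\cD}\an([X])$ for ancestral $\cD$. Finally, taking territories repeatedly moves us away from a cell of level $j$ by at most $r(\ell_{j-1}+\dots+\ell_0)\le\ell_j$ sites.
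\end{proof}

\begin{definition}
A \emph{model of level $j$} is given by probability kernels $\nu_x(\omega_x\mid\omega_y:\ y\text{ parent of }x)$, one for each cell $x$ of level $j$, which up to translation depend only on the colour of $x$. Its law $\Pp_j$ is obtained by sampling the labels in increasing order of colour.
\end{definition}

Kernels need only be defined for parent labels of positive probability. Bernoulli percolation is a model $\Pp_0=\Pp^p$ of level $0$. Since $q$ divides $B$, a model of level $j$ is invariant under translations by $\ell_{j+1}\Z^2$.

\begin{lemma}\label{lem:indep}
Let $F$ be an ancestral set of level $j$, possibly empty. Under $\Pp_j$, conditionally on $\omega_F$, the following hold.
\begin{enumerate}
\item The other labels are generated by the same kernels. In particular, the law of $\omega_S$ depends only on the labels of $F$ within distance $r$ of $S$. Labels on sets at mutual distances greater than $2r$ are independent.
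\item If $F$ contains a ring of cells of width at least $R$, then the labels inside this ring are independent of those outside.
\end{enumerate}
\end{lemma}

\begin{proof}
The law is the product of the kernels, and the factors belonging to $F$ involve only $\omega_F$. In the situation of (2), no factor involves cells on both sides of the ring.
\end{proof}

\subsection{The main results}

We will construct a model of level $J$ with few labels per cell and almost the same wrapping probability as $\Pp^p$. There are fewer than $B^4$ cells of level $J$, so this model can be evaluated by enumeration.

\begin{theorem}\label{thm:wrap}
There is a deterministic algorithm with the following property. Given a power of two $L\geq 4$, an integer $k\ge1$ and the first $O(k+\log L)$ binary digits of $p\in[0,1]$, it computes $\psi_L(p)$ to within $2^{-k}$ in time
\[
\exp\bigl(O\bigl((k+\log L)^{3/4}\bigr)\bigr).
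\]
\end{theorem}

\begin{theorem}\label{thm:pc}
There is a deterministic algorithm which, given $k\ge1$, computes a rational number $\tilde p$ with $|\tilde p-p_c|\le2^{-k}$ in time $\exp(O(k^{3/4}))$.
\end{theorem}

The constants are enormous, and the algorithm is not meant for practical use. We do not claim that the exponent $3/4$ is optimal. Whether $p_c$ can be computed in time polynomial in $k$ remains open.

\section{Proof of main results}\label{sec:proof}

For $L<B^2$, Theorem~\ref{thm:wrap} follows by direct enumeration. So let $L\ge B^2$, fix an integer $A\ge A_0+20\log_2L$, and set
\[
\eps:=2^{-A},\qquad m:=\lceil C_1A^{1/2}\rceil,\qquad D:=\lceil\exp(C_2A^{3/4})\rceil .
\]
We choose $C_1$ such that $m\ge m_B$ and $\exp(-c_Bm^2)\le\eps$ in Lemma~\ref{lem:arms}. The constant $C_2$ is determined in Section~\ref{ssec:rank}. Last, $A_0$ is taken so large that all quantities of size $\exp(O(A^{3/4}))$ below are at most $1/\eps$. Note that $\eps\le L^{-20}$. We round $p$ to a multiple of $\eps^6$, which changes $\psi_L(p)$ by at most $L^2\eps^6$.

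\subsection{The nodes}\label{ssec:nodes}

The algorithm cannot store configurations site by site. It only records how the large pieces of clusters intersect. The \emph{window} of a cell $X$ of level $j+1$ is the set of level-$j$ subcells of the $3\times3$ block centred at $X$.

\begin{definition}
At level $0$, a closed site has no node. An open site has one \emph{node}, namely the graph formed by the site and the open edges at it. For $X$ of level $j+1$, consider the union of the nodes of all cells in its window. The \emph{nodes} of $X$ are those components of this graph that contain both a node of a cell in $[X]$ and a node of a cell on the boundary of the window.

No cell of level $0$ is \emph{bad}. A cell of higher level is \emph{bad} if it has more than $m$ nodes or if its window contains a bad cell.
\end{definition}

\begin{lemma}\label{lem:nodes}
Let $x$ be a cell of level $j$.
\begin{enumerate}
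\item The nodes of $x$ are connected open subgraphs within $2\ell_j$ sites of $x$. They are determined by the configuration in this neighbourhood, and so is the event that $x$ is bad.
\item If a site $v\in x$ is joined by an open path to a site at distance at least $4\ell_j$, then some node of $x$ contains all open edges at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear at level $0$, and (1) follows by induction from $\ell_{j+1}+2\ell_j\le2\ell_{j+1}$. For (2) at level $j+1$, follow the path until it first enters a boundary cell of the window. Every site up to this point is joined to distance at least $2\ell_{j+1}\ge4\ell_j$. By induction, the open edges at such a site lie in a node of its level-$j$ cell. Consecutive nodes intersect, so all of them lie in one node of $x$.
\end{proof}

In particular, the nodes of $x$ are determined by the labels within distance $3$. They can only intersect nodes of cells within distance $4$.

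\subsection{Collars and tests}\label{ssec:tests}

Fix a model $\Pp_j$ with $j<J$ and a cell $X$ of level $j+1$. For $0\le t\le B$, let $Q_t$ be the set of level-$j$ cells within distance $t$ of $[X]$, and let $\Lambda_t$ be their union. Thus $Q_B$ is the window of $X$, and $T(X)\subseteq Q_r$. For $t\in\{w,2w,\dots,8w\}$, the \emph{collar}
\[
K_t:=\an(Q_{t+R}\setminus Q_{t-R})
\]
is contained in $Q_{t+2r}\setminus Q_{t-2r}$.

\begin{definition}
Let $\cS$ be the union of the nodes of the cells in $Q_{8w}$. Call the nodes of the cells in $Q_{8w}\setminus Q_{8w-1}$ \emph{boundary nodes}, and let $\pi$ be their partition by connectivity in $\cS$. The \emph{test} of $X$ is $\tau:=(\omega_{K_{8w}},\pi)$. The \emph{truncated test} $\tau^\circ$ equals a special symbol $\dagger$ if $Q_{8w}$ contains a bad cell, and equals $\tau$ otherwise.
\end{definition}

The test sits between the patterns of two boxes.

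\begin{lemma}\label{lem:sandwich}
\leavevmode
\begin{enumerate}
\item The test $\tau$ is a function of $\Pi_{\Lambda_{7w}}$ and the labels outside $Q_{7w-R}$.
\item For every $W\supseteq\Lambda_B$, the pattern $\Pi_W$ is a function of $\pi$ and the labels outside $Q_{8w-R}$. The same holds for the event that $\omega$ wraps.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $t=7w$. Let $\cS'$ consist of all open edges in $\Lambda_{t+4}$ and the nodes of the cells in $Q_{8w}\setminus Q_{t+2}$. By Lemma~\ref{lem:nodes}(1), every edge of $\cS$ lies in $\cS'$. By Lemma~\ref{lem:nodes}(2), every open edge in $\Lambda_{t+4}$ that is joined to a boundary node lies in $\cS$. Hence $\cS$ and $\cS'$ induce the same partition of the boundary nodes. For $\cS'$, this partition is determined by $\Pi_{\Lambda_t}$ and the configuration outside $\Lambda_t$.

(2) Consider an open path in $W$ between two sites of $\partial W$. By Lemma~\ref{lem:nodes}(2), each of its maximal segments in $\Lambda_{8w}$ is covered by a chain of intersecting nodes of cells in $Q_{8w}$. The chain begins and ends with boundary nodes, which are therefore $\pi$-equivalent. Conversely, $\pi$-equivalent nodes are joined by an open path in $W$. So $\Pi_W$ can be read off from $\pi$, the boundary nodes and the open edges with an end outside $\Lambda_{8w}$. For the wrapping event, take $W=\Lambda_B$.
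\end{proof}

\subsection{The coarsening step}\label{ssec:step}

We now construct $\Pp_{j+1}$ from $\Pp_j$. Let $F=F_X:=T(\an(\{X\})\setminus\{X\})$. By Lemma~\ref{lem:terr}, both $F$ and $F\cup T(X)$ are ancestral. For a value $\zeta$ of $\omega_F$ with positive probability, consider the matrix
\[
M(a,z):=\Pp_j(\omega_X=a,\ \tau^\circ=z\mid\omega_F=\zeta),
\]
with zero rows and columns omitted. By Lemma~\ref{lem:indep}, it depends only on the labels of $F\cap Q_B$. Let $\Xi$ be its number of entries, and let $\varrho$ be its $\|\cdot\|_1$-distance from the matrices of rank at most $D$.

Truncating the singular value decomposition gives a best approximation in the Frobenius norm. Carrying this out to sufficient precision, we obtain a rational matrix $U$ of rank at most $D$ with
\begin{equation}\label{eq:svd}
\|M-U\|_1\le\Xi^{1/2}\varrho+\eps^2 .
\end{equation}
We take $U=0$ if that is better, so that $\|M-U\|_1\le1$. Define $\err(X)\in[0,3]$ as
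\begin{equation}\label{eq:err}
\|M-U\|_1+\Pp_j(\tau^\circ=\dagger\mid\omega_F=\zeta)+\eps^5,
\end{equation}
rounded up to a multiple of $\eps^5$. This is a function of the labels of the parents of $X$. Its definition involves only $\Pp_j$.

For $1\le i\le j+1$, let $\Err_i$ be the sum of $\err(y)$ over all cells $y$ of level $i$, and let $\Bad_i$ be the number of bad cells of level $i$. We set $\Bad_0:=0$. Write $\Err_i^X$ and $\Bad_i^X$ for the contributions of those cells that lie in the $5\times5$ block centred at $X$.

\begin{definition}\label{def:step}
Let $v(a):=\Pp_j(\omega_X=a\mid\omega_F=\zeta)$, and write $M_a$ and $U_a$ for the rows of $M$ and $U$. Choose numbers $\theta_a\ge0$, at most $2D$ of them nonzero, such that
\begin{equation}\label{eq:cara}
\sum_a(\theta_a-1)U_a=0,\qquad \sum_a(\theta_a-1)\|M_a-U_a\|_1=0,\qquad \sum_a(\theta_a-1)\,v(a)\,\E_j[g\mid\zeta,a]=0,
\end{equation}
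where $g$ runs through the constant $1$ and the functions $\Err_i^X$, $\Bad_i^X$ with $1\le i\le j+1$. The kernel $\nu_X(\cdot\mid\zeta)$ is the probability vector $(\theta_av(a))_a$, rounded to multiples of $\eps^6$ without enlarging its support.
\end{definition}

The system \eqref{eq:cara} has rank at most $D+2J+2\le2D$ and is solved by $\theta\equiv1$. So a basic nonnegative solution has the required sparsity. The rounding costs at most $2D\eps^6\le\eps^5$ in total variation.

The contribution of the cells inside a level-$(j+1)$ cell $Y$ to $\Err_i$ or $\Bad_i$ depends only on level-$j$ labels within distance $B+3$ of $[Y]$. Thus, by Lemma~\ref{lem:indep}, the system \eqref{eq:cara} involves $\zeta$ only through parents of $X$ within distance $4$. We make all choices by a fixed, translation invariant rule. The kernels $\nu_X$ then define a model $\Pp_{j+1}$, whose support is contained in that of $\Pp_j$.

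\begin{lemma}\label{lem:labels}
Under $\Pp_j$, every cell of level $j$ takes at most $\mathcal L:=(2D)^{2^{q^2}}$ labels. Moreover, $\Xi\le\mathcal L^{18B^2}\le1/\eps$.
\end{lemma}

\begin{proof}
Level $0$ is trivial. At higher levels, let $\mathcal L_c$ be the number of labels of a cell of colour $c$. The parents have different colours, so $\mathcal L_c\le2D\prod_{c'<c}\mathcal L_{c'}$. This gives $\mathcal L_c\le(2D)^{2^{c-1}}$. Both $\omega_X$ and $\tau^\circ$ are functions of the $9B^2$ labels in $Q_B$.
\end{proof}

Next, we isolate the effect of coarsening one cell. Let $\cD$ be an ancestral set of level $j+1$ that contains the parents of $X$, but not $X$. We say that two laws $\Q$ and $\Q'$ \emph{differ by the step at $X$} if they give $\omega_\cD$ the same law, absolutely continuous with respect to its law under $\Pp_j$, and if, given $\omega_\cD$,
\begin{itemize}
\item under $\Q$, all remaining labels of level $j$ are generated by the kernels of $\Pp_j$;
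\item under $\Q'$, the label $\omega_X$ is drawn from $\nu_X$, and the rest is generated by the kernels of $\Pp_j$.
\end{itemize}

\begin{lemma}\label{lem:step}
Suppose that $\Q$ and $\Q'$ differ by the step at $X$.
\begin{enumerate}
\item For $W\supseteq\Lambda_B$, the laws of $(\omega_\cD,\Pi_W)$ under $\Q$ and $\Q'$ have total variation distance at most $\E_\Q[\err(X)]$. The same bound holds for the difference of the wrapping probabilities.
\item For $1\le i\le j+1$, the expectations of $\Err_i$ under $\Q$ and $\Q'$ differ by at most $3L^2\eps^5$. The same holds for $\Bad_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cells of $\cD$ within distance $R$ of $X$ are exactly the parents of $X$, because a cell of larger colour would have $X$ as a parent. Near $X$, conditioning on $\omega_\cD$ is therefore the same as conditioning on $\omega_F$. We condition on $\omega_\cD$ and ignore the rounding of $\nu_X$, which accounts for the terms with $\eps^5$.

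(1) The laws of $\tau^\circ$ are $\sum_aM_a$ and $\sum_a\theta_aM_a$. By the first two conditions in \eqref{eq:cara},
\[
\Bigl\|\sum_a(\theta_a-1)M_a\Bigr\|_1\le\sum_a(\theta_a+1)\|M_a-U_a\|_1=2\|M-U\|_1 .
\]
Hence the laws of $\tau$ have total variation distance at most $\|M-U\|_1+\Pp_j(\tau^\circ=\dagger\mid\zeta)$. By Lemma~\ref{lem:indep}(2), given $\omega_{K_{8w}}$, the labels outside $Q_{8w+R}$ are independent of $\pi$, and they have the same law under $\Q$ and $\Q'$. Now apply Lemma~\ref{lem:sandwich}(2).

(2) The step does not change the joint law of the labels outside $Q_{2r}$. So only $\Err_i^X$ and $\Bad_i^X$ can be affected, and their expectations are preserved by \eqref{eq:cara}. Finally, $\Err_i$ and $\Bad_i$ take values in $[0,3L^2]$.
\end{proof}

\subsection{Comparison of levels}\label{ssec:compare}

We will prove the following statement by induction on $j$:
\begin{equation}\tag{$H_j$}
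\E_{i-1}[\Bad_i]\le2\cdot10^iL^2\eps^3\quad\text{and}\quad\E_{i-1}[\Err_i]\le\eps\qquad\text{for all }1\le i\le j .
\end{equation}
Since $10^J\le L$, the first bound is at most $\eps^2$.

The induction rests on the fact that coarsening can be undone locally. Let $\cD$ be an ancestral set of level $j$, and let $0\le i\le j$. By Lemma~\ref{lem:terr}, taking territories $j-i$ times turns $\cD$ into an ancestral set of level $i$. The \emph{hybrid law} $\Pp_{j,i}^\cD$ is obtained by sampling $\omega_\cD$ from $\Pp_j$, and then all remaining labels of level $i$ from the kernels of $\Pp_i$. In particular, $\Pp_{j,j}^\cD=\Pp_j$.

\begin{lemma}\label{lem:hybrid}
Assume $(H_j)$.
\begin{enumerate}
\item For $1\le i\le j$, the expectations of $\Bad_i$ and $\Err_i$ under $\Pp_{j,i}^\cD$ exceed those under $\Pp_{i-1}$ by at most $\eps^4$. In particular, they are at most $2\eps^2$ and $2\eps$, respectively.
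\item Let $W$ contain every level-$j$ cell within distance $2$ of the complement of $\cD$. For $0\le i\le j$, the laws of $(\omega_\cD,\Pi_W)$ under $\Pp_j$ and $\Pp_{j,i}^\cD$ have total variation distance at most $L\eps$.
\item The wrapping probabilities under $\Pp_j$ and $\Pp_0$ differ by at most $L\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass from $\Pp_{h-1}$ to $\Pp_h$ by performing the steps at all cells of level $h$, in increasing order of colour. We pass from $\Pp_{j,h}^\cD$ to $\Pp_{j,h-1}^\cD$ by undoing, in decreasing order of colour, the steps at those cells of level $h$ that do not belong to the iterated territory of $\cD$. In both cases, the cells whose steps are in force always form an ancestral set.

Thus $\Pp_{j,i}^\cD$ is reached from $\Pp_{i-1}$, via $\Pp_j$, by performing or undoing at most $4L^2$ steps, all at cells of level at least $i$. Lemma~\ref{lem:step}(2) and $12L^4\eps^5\le\eps^4$ give (1).

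For (2), note that $W$ contains the $3\times3$ block around each cell $y$ whose step is undone. When the step at a cell $y$ of level $h$ is undone, the labels of its parents still have the same law as under $\Pp_{j,h}^\cD$. By Lemma~\ref{lem:step}(1) and part (1), level $h$ contributes at most $2\eps$ to the distance. The total is at most $2J\eps\le L\eps$. The same argument with $\cD=\emptyset$ and $i=0$ proves (3).
\end{proof}

We return to a fixed cell $X$ of level $j+1$. For $t\in\{w,2w,\dots,6w\}$, put $u:=t+w/2$ and
\begin{equation}\label{eq:zone}
Z_t:=Q_{u+2r}\setminus Q_{u-2r},\qquad W_t:=\Lambda_{u+3r}\setminus\Lambda_{u-3r}.
\end{equation}
Write $Z_t^c$ for the complement of $Z_t$. The ancestral set $\an(Z_t^c)$ does not meet $Q_{u+r}\setminus Q_{u-r}$.

\begin{lemma}\label{lem:overflow}
Assume $(H_j)$. Then $X$ has more than $m$ nodes with $\Pp_j$-probability at most $\eps^3$.
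\end{lemma}

\begin{proof}
Each node of $X$ contains an open path crossing $W_t$. By Lemma~\ref{lem:nodes}(2), every crossing cluster of $W_t$ is covered by nodes of cells in the window, so it meets at most one node of $X$. Hence, if $X$ has more than $m$ nodes, each of the six rings $W_t$ has more than $m$ crossing clusters. These six events are independent by Lemma~\ref{lem:indep}(1).

The number of crossing clusters of $W_t$ is a function of $\Pi_{W_t}$. It is at most the number of crossing clusters of $\Lambda_{u+1}\setminus\Lambda_u$. For $\cD=\an(Z_t^c)$, the sites of the latter ring are independent Bernoulli variables under $\Pp_{j,0}^\cD$. By Lemmas~\ref{lem:arms} and~\ref{lem:hybrid}(2), each of the six events has probability at most $\eps+L\eps\le\eps^{1/2}$.
\end{proof}

\subsection{The single- and multi-ring estimates}\label{ssec:rank}

It remains to show that $M$ is close to a matrix of rank $D$. We start with a general fact about products.

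\begin{lemma}\label{lem:product}
Let $G_1,\dots,G_n$ be nonnegative matrices whose product is defined. Suppose that $G_b(x,y)\le\mu_b(y)$ for all $x,y$, where $\sum_y\mu_b(y)\le H$. Then, for every integer $d\ge1$, there is a matrix $G$ of rank at most $nd$ with
\[
\|G_1\cdots G_n-G\|\le H^nd^{-(n-1)/2}.
\]
\end{lemma}

\begin{proof}
Discard the indices of measure zero. For $b\ge2$, the operator $G_b:L^2(\mu_b)\to L^2(\mu_{b-1})$ has an integral kernel bounded by $1$. Its Hilbert--Schmidt norm is thus at most $H$. So it is the sum of an operator of rank at most $d$ and a remainder $\Delta_b$ of operator norm at most $Hd^{-1/2}$. The matrix
\[
G:=G_1\cdots G_n-G_1\Delta_2\cdots\Delta_n
\]
has rank at most $nd$, as one sees by replacing the factors one at a time. The inclusion $\ell^\infty\to L^2(\mu_n)$ and the map $G_1:L^2(\mu_1)\to\ell^\infty$ both have norm at most $H^{1/2}$. Since $\|\cdot\|$ is the operator norm on $\ell^\infty$, the claim follows.
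\end{proof}

Condition on $\omega_F=\zeta$. A \emph{state at radius $t$} is a value $(\lambda,\Pi)$ of $(\omega_{K_t},\Pi_{\Lambda_t})$ that is attained by some configuration and for which $\lambda$ has positive conditional probability. Given such a state, sample the labels outside the collar conditionally on $\zeta$ and $\lambda$. Gluing then produces a state at radius $t+w$. This defines a stochastic matrix $P_t$.

By Lemma~\ref{lem:indep}(2), the labels inside and outside a collar are conditionally independent. Together with Lemma~\ref{lem:sandwich}(1), this shows that $\omega_X$, the states at radii $w,\dots,7w$, and $\tau$ form a Markov chain. Therefore the joint law $M^*$ of $(\omega_X,\tau)$ factorizes as
\begin{equation}\label{eq:factor}
M^*=P_{\rm first}\,P_wP_{2w}\cdots P_{6w}\,P_{\rm last},
\end{equation}
where $P_{\rm first}$ is nonnegative with $\|P_{\rm first}\|_1=1$, and $P_{\rm last}$ is stochastic.

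Let $s$ be the least integer with $B^s\ge w(A^{1/4}+4)$. Then $B^s=O(A^{1/4})$.

\begin{lemma}\label{lem:ring}
If $C_2$ is large enough, the following holds. Assume $(H_j)$ and $j\ge s$. Let $t\in\{w,\dots,6w\}$ and $u=t+w/2$. There is a function $\delta_t$ of the labels of $F\cap(Q_{u+6r}\setminus Q_{u-6r})$ such that $\E_j[\delta_t]\le\eps^{1/2}$ and
\[
\|P_t-P_t^0\|\le\delta_t
\]
for some matrix $P_t^0$ of rank at most $D/6$.
\end{lemma}

\begin{proof}
\emph{Step 1: Going down $s$ levels.} Let $i:=j-s$ and $\cD:=F\cup\an(Z_t^c)$, with $Z_t$ from \eqref{eq:zone}. The collars $K_t$ and $K_{t+w}$ lie in $\cD$. Define $\tilde P_t$ like $P_t$, but with the hybrid law $\Pp_{j,i}^\cD$ in place of $\Pp_j$.

Let $\eta$ be the total variation distance between the conditional laws of $\Pi_{W_t}$ given $\omega_\cD$, under $\Pp_j$ and under $\Pp_{j,i}^\cD$. It depends only on the labels of $\cD$ in $Q_{u+5r}\setminus Q_{u-5r}$. By Lemma~\ref{lem:hybrid}(2), $\E_j[\eta]\le L\eps$. The state at radius $t+w$ is a function of the state at radius $t$, of $\omega_\cD$, and of $\Pi_{W_t}$. Moreover, given $\omega_F$, the variable $\eta$ is independent of $\omega_{K_t}$. Consequently,
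\begin{equation}\label{eq:s1}
\|P_t-\tilde P_t\|\le2\,\E_j[\eta\mid\omega_F].
\end{equation}

\emph{Step 2: Thin rings.} Put $n:=\lceil A^{1/4}\rceil+1$. For $b=0,\dots,n$, let $\Lambda'_b$ be the box $\Lambda_u$ enlarged by $(b+1)w$ cells of level $i$. All these boxes lie in $\Lambda_{u+1}$, because $(n+1)w\le B^s$. Define the collar $K'_b$ and the states of $\Lambda'_b$ as before, now with cells of level $i$.

The cells of $\cD\setminus F$ lie outside $Q_{u+r}\setminus Q_{u-r}$. Hence every cell of $K'_b$ either has its label fixed by $\omega_F$, or is generated by a kernel of $\Pp_i$ from parents in $K'_b$. It follows that, under the hybrid law and given $\omega_F$, the labels of the disjoint collars $K'_b$ are independent. Furthermore, once $\omega_F$ and $\omega_{K'_b}$ are fixed, no kernel of the hybrid law involves free labels on both sides of $K'_b$. As in \eqref{eq:factor}, we obtain
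\[
\tilde P_t=P_{\rm in}\,P'_1\cdots P'_n\,P_{\rm out}
\]
with stochastic matrices, where $P'_b$ leads from the states of $\Lambda'_{b-1}$ to those of $\Lambda'_b$. By the independence of the collars, in every row of $P'_b$ the label part $\lambda$ of the new state has the same law
\[
\chi_b(\lambda):=\Pp_{j,i}^\cD(\omega_{K'_b}=\lambda\mid\omega_F).
\]

We count the states $(\lambda,\Pi)$ of $\Lambda'_b$ with a given $\lambda$. Let $\mathcal A$ be the ring formed by the nine outermost layers of level-$i$ cells of $\Lambda'_b$. The configuration on $\mathcal A$ is determined by $\lambda$. If $\mathcal A$ has $h$ crossing clusters, choose one site of $\partial\Lambda'_b$ in each of them. The pattern $\Pi$ is determined by the partition that it induces on these $h$ sites. By planarity this partition is non-crossing, so there are at most $4^h$ possibilities.

Call $\lambda$ \emph{good} if no cell in the middle layer of $\mathcal A$ is bad. By Lemma~\ref{lem:nodes}, this is indeed a property of $\lambda$, and every crossing cluster of $\mathcal A$ contains a node of a cell in the middle layer. That layer has at most $12B^{s+1}$ cells. For good $\lambda$, the number of states is therefore at most
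\[
H:=4^{12mB^{s+1}}=\exp(O(A^{3/4})).
\]

Let $G_b$ be $P'_b$ with all columns set to zero whose $\lambda$ is not good. Then $G_b$ satisfies the hypothesis of Lemma~\ref{lem:product}, with $\mu_b(\lambda,\Pi):=\chi_b(\lambda)$ for good $\lambda$ and $\mu_b(\lambda,\Pi):=0$ otherwise. Writing $\eta_b$ for the $\chi_b$-probability that $\lambda$ is not good, we have
\begin{equation}\label{eq:s2}
\|P'_1\cdots P'_n-G_1\cdots G_n\|\le\sum_{b=1}^n\eta_b .
\end{equation}
The middle layers for different $b$ are disjoint. So the expectation of $\sum_b\eta_b$ is at most that of $\Bad_i$ under the hybrid law, which is at most $2\eps^2$ by Lemma~\ref{lem:hybrid}(1).

\emph{Step 3: The rank.} Apply Lemma~\ref{lem:product} with $d:=\lceil H^4\,2^{2A^{3/4}}\rceil$. Since $n\ge2$ and $n-1\ge A^{1/4}$, the error is at most
\[
H^{n-2(n-1)}\,2^{-(n-1)A^{3/4}}\le\eps .
\]
The rank is at most $nd=\exp(O(A^{3/4}))$, with a constant that does not depend on $C_2$. We choose $C_2$ such that $6nd\le D$. In view of \eqref{eq:s1} and \eqref{eq:s2}, the lemma holds with
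\[
\delta_t:=2\,\E_j[\eta\mid\omega_F]+\sum_b\eta_b+\eps .
\]
This function depends only on the stated labels by Lemma~\ref{lem:indep}(1). Its expectation is at most $2L\eps+2\eps^2+\eps\le\eps^{1/2}$.
\end{proof}

The accuracy of a single ring is limited by the errors of the earlier levels. Composing six rings takes us well below this limit, and this is what closes the induction.

\begin{lemma}\label{lem:multi}
Assume $(H_j)$, and let $C_2$ be large enough. The $\|\cdot\|_1$-distance of $M^*$ from the matrices of rank at most $D$ has $\Pp_j$-expectation at most $\eps^3$.
\end{lemma}

\begin{proof}
If $j<s$, then $\hat X$ has at most $9B^{2s}=O(A^{1/2})$ sites. In this case $M^*$ has at most $D$ rows and the distance is zero. If $j\ge s$, then by \eqref{eq:factor} the matrix
\[
M^*-P_{\rm first}\,(P_w-P_w^0)\cdots(P_{6w}-P_{6w}^0)\,P_{\rm last}
\]
has rank at most $6\cdot D/6$. Its $\|\cdot\|_1$-distance from $M^*$ is at most $\delta_w\delta_{2w}\cdots\delta_{6w}$. The six factors depend on sets of labels at mutual distances greater than $2r$. They are thus independent, and the expectation of their product is at most $\eps^3$.
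\end{proof}

\subsection{Putting everything together}

\begin{lemma}\label{lem:ind}
The statement $(H_j)$ holds for all $0\le j\le J$.
\end{lemma}

\begin{proof}
The statement $(H_0)$ is empty. Assume $(H_j)$ with $j<J$. Every cell of level $j$ lies in nine windows. By Lemmas~\ref{lem:hybrid}(1) and~\ref{lem:overflow},
\[
\E_j[\Bad_{j+1}]\le9\,(2\cdot10^jL^2\eps^3+\eps^4)+L^2\eps^3\le2\cdot10^{j+1}L^2\eps^3 .
\]
Next, fix $X$ of level $j+1$. We have $\Pp_j(\tau^\circ=\dagger)\le\E_j[\Bad_j]\le2\eps^2$. Padding with zero columns, we also have $\|M-M^*\|_1\le2\,\Pp_j(\tau^\circ=\dagger\mid\omega_F)$. So Lemma~\ref{lem:multi} yields $\E_j[\varrho]\le\eps^3+4\eps^2$. From \eqref{eq:svd}, \eqref{eq:err} and Lemma~\ref{lem:labels}, we get
\[
\E_j[\err(X)]\le\eps^{-1/2}(\eps^3+4\eps^2)+3\eps^2+2\eps^5\le9\eps^{3/2}.
\]
Summing over at most $L^2$ cells gives $\E_j[\Err_{j+1}]\le\eps$.
\end{proof}

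\begin{proof}[Proof of Theorem~\ref{thm:wrap}]
Take $A:=A_0+20\log_2L+k$. For $j=0,\dots,J$ in turn, the algorithm computes three pieces of data for each colour. The first is the list of the at most $\mathcal L$ possible labels. A label of level $j+1$ is stored as a tuple of pointers to labels of level $j$. The second is the kernel $\nu_x$. The third is a table, which has one entry for every assignment of positive probability of labels to the cells within distance $7$ of $x$. The entry records
\begin{itemize}
\item whether $x$ is bad and, if not, the number of its nodes;
\item for each cell $y$ within distance $4$ such that neither $x$ nor $y$ is bad, which nodes of $x$ intersect which nodes of $y$;
\item for each $1\le i\le j$, the contributions to $\Err_i$ and $\Bad_i$ of the cells inside $x$.
\end{itemize}
The nodes of a cell are numbered by their lexicographically first constituent node of the level below. This numbering is the same in all entries.

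Suppose that these data are known at level $j$, and that the level-$j$ labels of a bounded set of cells are given. Then the following can be found by computing components of a graph with $O(m)$ vertices: the truncated test of a cell $X$ of level $j+1$, whether $X$ is bad and, if it is not, its nodes and their intersections with those of nearby cells that are not bad.

By Lemma~\ref{lem:indep}(1), the entries of $M$ and the coefficients in \eqref{eq:cara} are sums over the labels of $O(1)$ cells. Each sum has $\mathcal L^{O(1)}$ terms. The kernels and the table entries are dyadic numbers with $O(A)$ bits. The matrix $U$ and a basic solution of \eqref{eq:cara} can be found in time polynomial in $\Xi$ and $A$. Since $\err(X)$ and $\nu_X$ are rounded, the bit lengths do not grow with $j$. Each level therefore takes time $\mathcal L^{O(1)}=\exp(O(A^{3/4}))$, and there are $J\le A$ levels.

At level $J$, we enumerate all assignments of labels to the fewer than $B^4$ cells. Suppose that no cell is bad. Form the graph whose vertices are the nodes, two of them being adjacent if they intersect. Assign to each edge the displacement, of length at most $4$, between the two cells. Then $\omega$ wraps if and only if this graph has a cycle of nonzero total displacement. Indeed, a non-contractible open cycle is covered by a chain of nodes by Lemma~\ref{lem:nodes}(2). Conversely, a cycle of nodes with nonzero displacement lifts to an open path in $\Z^2$ from a site to a nontrivial translate of it by $L\Z^2$.

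The algorithm returns the $\Pp_J$-probability that $\omega$ wraps and no cell of level $J$ is bad. By Lemmas~\ref{lem:ind} and~\ref{lem:hybrid}, and taking the rounding of $p$ into account, its error is at most $L\eps+2\eps^2+L^2\eps^6\le2^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
Let $\delta:=2^{-k-1}$. By Lemma~\ref{lem:window}, there is a power of two $L=2^{O(k)}$ such that $\psi_L(p)\le1/4$ for $p\le p_c-\delta$ and $\psi_L(p)\ge3/4$ for $p\ge p_c+\delta$. Starting from $[a,b]=[0,1]$, we bisect $k+1$ times. At the midpoint $p$, we compute $\psi_L(p)$ to within $1/8$ by Theorem~\ref{thm:wrap}. If the result is at least $1/2$, we set $b:=p$, and otherwise $a:=p$. The inequalities $a<p_c+\delta$ and $b>p_c-\delta$ are preserved. At the end $b-a=\delta$, so $|a-p_c|\le2\delta=2^{-k}$.
\end{proof}

\subsection{The percolation estimates (proofs)}\label{ssec:perc}

A \emph{$*$-path} may use diagonal steps in addition to lattice edges. Call a path \emph{rare} if it is an open path and $p\le p_c$, or if it is a closed $*$-path and $p>p_c$. We use planar duality between these two kinds of paths, and the Russo--Seymour--Welsh bounds at $p_c$ for the square lattice and its matching lattice, \cite{Rus81,Kes82}. By monotonicity in $p$, the latter give a constant $c_0>0$ such that, for all $p$ and all $\rho\ge1$,
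\begin{equation}\label{eq:rsw}
\Pp^p\bigl(\text{a rare path joins }[-\rho,\rho]^2\text{ to the complement of }[-2\rho,2\rho]^2\bigr)\le1-c_0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:arms}]
We follow \cite{Aiz97}. Suppose that the ring has more than $m\ge2$ crossing clusters. Then it is crossed by $m$ disjoint rare paths. For $p>p_c$, this holds because cyclically consecutive crossing clusters are separated by a closed $*$-crossing.

Let $\gamma=\gamma(B)>0$ be small and $h:=\lfloor\gamma m\rfloor$, which is positive for $m\ge m_B$. If $\ell<20h$, then the outer boundary has at most $12B\ell<m$ sites and the event is empty. Otherwise, choose $h$ disjoint concentric subrings of width $\lfloor\ell/h\rfloor$, and put $\rho:=\lfloor\ell/(10h)\rfloor$. The middle line of each subring is covered by $K\le CBh$ squares of radius $\rho$ whose doubles lie in the interior of the subring. Each of the $m$ paths contains a piece in the subring that joins one of these squares to the complement of its double.

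We sum over the ways of distributing $m$ pieces among $K$ squares. By \eqref{eq:rsw} and the inequality of van den Berg and Kesten \cite{BK85}, a given subring contains $m$ disjoint such pieces with probability at most
\[
\binom{m+K}{K}(1-c_0)^m\le(1-c_0)^{m/2},
\]
provided that $\gamma$ is small enough. The subrings are independent, so the event has probability at most $(1-c_0)^{mh/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
We use the decision tree argument of \cite{DRT19}. Let $g_n(p)$ be the probability that an open path joins the origin to distance $n$. For $p\le p_c$, applying \eqref{eq:rsw} in disjoint annuli gives $g_n(p)\le Cn^{-\alpha}$ for some $\alpha\in(0,1)$.

The event can be decided by choosing $i\in\{1,\dots,n\}$ uniformly and exploring the open clusters of $\{v:|v|=i\}$ in $[-n,n]^2$. For fixed $i$, a site $v$ is examined with probability at most $C(1+||v|-i|)^{-\alpha}$. On average over $i$, this is at most $Cn^{-\alpha}$. The inequality of \cite{OSSS05} bounds the variance of an indicator by the sum of the influences of the sites, each weighted by its probability of being examined. With Russo's formula, it gives
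\[
g_n(1-g_n)\le Cn^{-\alpha}g_n' .
\]
As $g_n\le p_c<1$, integration yields $g_n(p)\le\exp(-c\delta n^\alpha)$ for $p\le p_c-\delta$. The same argument applies to closed $*$-paths for $p\ge p_c+\delta$.

If $\omega$ wraps, some site is joined by an open path to distance $L/4$. If $\omega$ does not wrap, then the cylinder $(\Z/L\Z)\times\{0,\dots,L/4\}$ is crossed by a closed $*$-path. A union bound over the starting site completes the proof.
\end{proof}

\end{document}
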